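# Listing even cycles within the best known detection time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $k$, we list all $t$ cycles of length $2k$ in a graph with $n$ vertices and $m$ edges in deterministic time $\tilde O(\min\{n^2,m^{2k/(k+1)}\}+t)$. This answers a question of Vassilevska Williams and Westover. The sparse bound was known to follow from the Unbalanced Supersaturation Conjecture of Jin and Zhou. We also show that this conjecture is false.

## 1. Introduction

Throughout, $G$ is a simple undirected graph with $n$ vertices, none isolated, $m$ edges, and $t$ cycles of length $2k$. The integer $k$ is fixed, and $\tilde O$ hides a factor $(\log n)^{O_k(1)}$.

A $2k$-cycle can be detected in time $O(n^2)$ (Yuster and Zwick [YZ]) and in time $O(m^{2k/(k+1)})$ (Dahlgaard, Knudsen and Stöckel [DKS]). Can all $2k$-cycles be listed within these bounds, plus the size of the output? This question is raised in [VW] and again in [NNP]. The best previous bounds are as follows.

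| Cycles | Listing time | Source |
|---|---|---|
| $C_{2k}$ | $\tilde O(m^{2-1/k}+t)$ | Alon, Yuster, Zwick [AYZ2] |
| $C_4$ | $\tilde O(\min\{n^2,m^{4/3}\}+t)$ | Jin, Xu [JX]; Abboud et al. [AKLS] |
| $C_6$ | $\tilde O(n^2+t)$ | Jin, Vassilevska Williams, Zhou [JVZ] |
| $C_6$ | $\tilde O(m^{8/5}+t)$ | Vassilevska Williams, Westover [VW] |
| $C_{2k}$ | $\tilde O(m^{(2k^2-k+1)/(k^2+1)}+t)$ | Nakos, Ngo, Panayi [NNP] |

I also recall an announcement by Stern and Zamir of $\tilde O(n^2+t)$ for lengths up to 16, which I have not been able to confirm.

We answer the question for all $k$.

**Theorem 1.** For every fixed $k\ge2$, a deterministic algorithm lists all $2k$-cycles of $G$ in time
$$\tilde O\big(\min\{n^2,\ m^{2k/(k+1)}\}+t\big).$$

The exponent of $m$ is new for every $k\ge3$. For $C_6$ it drops from $8/5$ to $3/2$, and for $C_8$ from $29/17$ to $8/5$. Since the case $k=2$ is known, we assume $k\ge3$. Our proof does not give an explicit power of the logarithm in the sparse bound.

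Jin and Zhou (see [VW]) derived the sparse bound from their *Unbalanced Supersaturation Conjecture*. It states that a bipartite graph with parts $A,B$ and
$$m\ge100k\big(|A|+|B|+(|A||B|)^{(k+1)/(2k)}\big)$$
has $t=\Omega\big(m^{2k}/(|A||B|)^k\big)$.

**Theorem 2.** This conjecture is false for $k=3$.

**Method.** We start from the idea behind He's bound on $\mathrm{ex}(n,C_{2k})$ [He], which builds on work of Bondy–Simonovits, Pikhurko and Bukh–Jiang. If a level of a breadth-first tree fails to expand, then a path zigzagging between levels closes through the tree into a cycle of length exactly $2k$. As in [He], we first regularize degrees, and we follow the expansion through three consecutive levels when two do not suffice.

We use this idea in two ways. In Section 3, it charges wasted search steps to subpaths of $2k$-cycles. In Sections 4 and 5, it shows that there is a place to cut the cycles in half so that both halves are cheap to search.

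Other ideas we borrow are consistent tie-breaking among paths (Demetrescu and Italiano [DI]), counting zigzags (Morris and Saxton [MS]), and splitting into uniform instances (Marx [Ma]). Besides colour coding, Theorem 1 uses one published result.

**Supersaturation theorem** (see [JY]). For each $k\ge2$ there are $c,C>0$ such that every graph with $N$ vertices and $e\ge CN^{1+1/k}$ edges has at least $c(e/N)^{2k}$ cycles of length $2k$.

## 2. Regular rings

The elements of $\mathbb Z_{2k}$ are *positions*. *Link* $i$ is the pair $\{i,i+1\}$. An *arc* $i\to i'$ is a directed link, with tail $i$ and head $i'$.

A *ring* consists of disjoint sets $V_i\subseteq V(G)$ and sets $E_i\subseteq E(G)$ of edges between $V_i$ and $V_{i+1}$, for $i\in\mathbb Z_{2k}$. A *ring cycle* has one vertex in each $V_i$ and one edge in each $E_i$. The degree of $v\in V_i$ along $i\to i'$ is its number of ring neighbours in $V_{i'}$.

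A ring is *$K$-regular* if all $V_i$ are nonempty and, along each arc, the degrees are positive and differ by a factor of at most $K$.

**Lemma 3.** In time $\tilde O(m)$ one can find $\tilde O(1)$ rings, each $K$-regular with $K=\tilde O(1)$, such that every $2k$-cycle of $G$ is a ring cycle of one of them.

*Proof.* Deterministic colour coding [AYZ1] gives, in time $\tilde O(m)$, a family of $O(\log n)$ rings covering all $2k$-cycles. We treat each separately.

Let $\Delta_\alpha$ be the maximum degree along an arc $\alpha$. Rings with some $\Delta_\alpha=0$ are always discarded. The *potential* of a ring is $\prod_\alpha\Delta_\alpha\in[1,n^{4k}]$, and its *profile* is $(\lfloor\log_2\Delta_\alpha\rfloor)_\alpha$. There are at most $L=(1+\log_2n)^{4k}$ profiles. Put $K=2(8kL)^{4k}$.

We keep at most $L$ active rings. In each round, do the following for each active ring, with its values $\Delta_\alpha$ held fixed. Repeatedly delete a vertex whose current degree along some $\alpha$ is less than $\Delta_\alpha/K$, and mark its current edges along that arc with $\alpha$. If anything remains, it is $K$-regular, and we output it.

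For each $\alpha$, form a *child* from the ring as it was before the deletions, keeping on the link of $\alpha$ only the edges marked $\alpha$. Its potential is smaller by a factor of at least $K$. Every destroyed ring cycle belongs to a child, as one sees from its first deleted vertex.

Finally, take the union of all children with the same profile. These unions are the new active rings. There are at most $4kL$ children, so each $\Delta_\alpha$ of a union is at most $8kL$ times that of any of its members. Thus the largest potential at least halves in each round, and there are $O(\log n)$ rounds. ∎

## 3. The algorithm

Fix a ring. A *window* is an interval $[a,b]$ of positions, of length $b-a\le k$. Its *paths* are the ring paths $v_a\dots v_b$ with $v_i\in V_i$. Let $P[a,b]$ be the number of pairs $(v_a,v_b)$ joined by such a path.

Order the paths of a window lexicographically. A path is *canonical* if it is the least path with its ends. Replacing a subpath by a smaller one with the same ends makes a path smaller. Hence subpaths of canonical paths are canonical, and the canonical paths with one end fixed form a tree.

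A *rule* $\alpha\to\alpha'$ consists of two paths of one subwindow, with the same ends and with $\alpha'<\alpha$. A *description* of a window consists of its canonical paths and a set of rules with distinct left sides, such that every noncanonical path of the window contains a left side.

**Lemma 4.** Let the window $J$ be obtained from the window $I$ by adding one position. A description of $I$ can be extended to a description of $J$ in time $\tilde O(m+P(I)+P(J)+t)$.

*Proof.* We treat $I=[a,b]$ and $J=[a,b+1]$. The other direction is the same, since we use only the replacement property of the order. Let $j=b-a\le k-1$. The case $j=0$ is trivial, so assume $j\ge1$.

Process the roots $v\in V_a$ one at a time. Call a path *blocked* if one of its suffixes is the left side of a rule created for an earlier root. Let $T$ be the tree of canonical paths of $I$ from $v$, and let $\lambda$ be the number of these paths. Let $A$ be the set of unblocked paths $\pi x$ of $J$, where $\pi$ is one of these paths.

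Canonical paths are never blocked. So the canonical paths of $J$ from $v$ are the least members of $A$ for each end $x$. For every other $\rho\in A$, take its shortest suffix $\alpha$ for which some member of $A$ has a smaller suffix $\alpha'$ with the same ends. Create the rule $\alpha\to\alpha'$.

These left sides are new because $\rho$ was unblocked. They are distinct because $\rho$ is determined by its last edge. Together with the old rules, we obtain a description of $J$.

*Generating $A$.* For certain paths $\alpha$ ending in $V_b$, keep a list of neighbours in $V_{b+1}$ of the last vertex, containing every $x$ for which $\alpha x$ is unblocked. Initially only one-vertex paths have lists, namely their adjacency lists.

To process $\pi$, find its longest suffix $\alpha$ that has a list. Delete from this list every $x$ with $\alpha x$ blocked, and copy the result to all longer suffixes of $\pi$. Those suffixes have not been seen before, so no left side consists of one of them followed by a vertex. Hence the surviving $x$ are exactly those with $\pi x\in A$. Charge each deletion to the creation of the entry. The total time is then $\tilde O(m+\sum_v(\lambda+|A|))$.

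*Bounding $|A|$.* Let $z$ be the number of left sides created for $v$ that lie on a $2k$-cycle of $G$. Then $\sum_vz=O(t)$. Let $N_i$ count the pairs $(u,x)$ such that $u$ has depth $i$ in $T$ and some member of $A$ passes through $u$ and ends at $x$. Thus $N_j=|A|$ and $\sum_vN_0=P(J)$. It suffices to show that, for $i<j$,
$$N_{i+1}\le k(\lambda+N_i)+N_i+z. \tag{1}$$

For $u$ at depth $i$, define a bipartite graph $H_u$ as follows. For each child $u'$ of $u$ and each $x$, take the least member of $A$ through $u'$ that ends at $x$, if one exists, and put its last edge in $H_u$. These graphs have $N_{i+1}$ edges and at most $\lambda+N_i$ vertices in total.

The neighbours of $x$ in $H_u$ lie below distinct children of $u$. All but one of the corresponding paths created a rule whose left side starts exactly at $u$. Call the remaining edge at $x$ *exceptional*. There are $N_i$ exceptional edges.

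Repeatedly delete vertices of degree at most $k$ from the graphs $H_u$. This removes at most $k(\lambda+N_i)$ edges. Put $r=k-(j-i)\in[1,k-1]$. Each remaining edge $w_0x_1$ extends greedily to a path $w_0x_1w_1\dots x_rw_r$ in $H_u$, with $w_0$ and $w_r$ below different children of $u$. Together with the two tree paths from $u$, this is a cycle of length $2(j-i)+2r=2k$. So each remaining nonexceptional edge is counted by $z$. This proves (1). ∎

A window $I$ of length $j$ is *$B$-accessible* if there are windows $I_0\subset\dots\subset I_j=I$ such that $I_l$ has length $l$ and $P(I_l)\le B$ for all $l$. Put
$$q=\max\{m^{1/(k+1)},\ t^{1/(2k)}\}.$$

**Proposition 5.** There is $M=M(k)$ with the following property. For every graph $G$, every $K\ge2$ and every $K$-regular ring in $G$, there is a position $i$ such that both $[i,i+k]$ and $[i+k,i+2k]$ are $K^Mq^{2k}$-accessible.

*Proof of Theorem 1, assuming Proposition 5.* Consider a ring from Lemma 3. There are $O(1)$ choices of $i$ and of chains of windows leading to $[i,i+k]$ and $[i+k,i+2k]$. Run Lemma 4 along all these choices in parallel, until one finishes. Since always $P\le n^2$, Proposition 5 bounds the time by $\tilde O(\min\{n^2,q^{2k}\}+t)$.

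For each pair of ends occurring in both windows, list all paths between them in each window. To do so, start at the canonical path and apply rules backwards in all possible ways, indexing rules by their right sides and exploring each path once. Every path is reached, since applying rules forwards decreases a path and stops only at the canonical one. Each path is generated $O(k^2)$ times, since left sides are distinct.

Every combination of two such paths is a ring cycle, and all ring cycles arise. So this step costs $\tilde O(1)$ per ring cycle. Remove duplicates between rings by sorting. Finally, $q^{2k}\le m^{2k/(k+1)}+t$. ∎

## 4. Failure to expand gives many cycles

A *tree system* of length $j$ is a nonempty set $F$ of paths $v_0\dots v_j$ in $G$ with the following property: two members with the same $v_0$ and the same $v_i$ agree on $v_0,\dots,v_i$. Let $Q_l$ be the largest number of members that share their last $l+1$ vertices.

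**Lemma 6.** There is $C=C(k)$ such that the following holds. Let $F$ be a tree system of length $j\in[1,k-1]$. Assign to each $\pi\in F$ exactly $d$ neighbours $x$ of its last vertex, none of them on $\pi$. Form the tree system $F^+$ by keeping one path $\pi x$ for each ordered pair of ends that occurs, and put $b=d|F|/|F^+|$. If $d,b\ge C$, then for some $l\in[1,j]$,
$$t\ \ge\ \frac{|F|\,(db)^{k-l}}{C\,Q_l}.$$

*Proof.* Put $c=16k^2$ and $\kappa=1/(2kc^k)$. Group the $d|F|$ paths $\pi x$ by their ends. Discard the groups of size less than $b/2$. At least half of the paths remain.

Refine each group $S$, starting with $i=0$. If at least $|S|/c$ of its members share the vertex $v_{i+1}$, replace $S$ by those members, increase $i$, and repeat. The size stays at least $b/(2c^k)>1$, so the process stops at some $i<j$. At that point the members of $S$ share $v_0,\dots,v_i$. By the tree property, a given vertex occurs at a given index in $(i,j]$ in fewer than $|S|/c$ members.

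Keep the refined groups with one value of $i$, chosen so that they contain at least $\kappa d|F|$ paths. Put $l=j-i$ and $r=k-l$. Form a bipartite graph in which $\pi\in F$ is adjacent to $S$ if $\pi x\in S$ for some $x$. Repeatedly delete any $\pi$ of degree less than $\kappa d/4$ and any $S$ of degree less than $|S|/4$. At least half of the edges survive. Hence at least $\kappa|F|/2$ members of $F$ survive.

Fix a surviving $\pi_0=v_0\dots v_j$ and call $v_i,\dots,v_j$ *used*. We build a walk $\pi_0,S_1,\pi_1,\dots,S_r,\pi_r$ in the surviving graph. All its paths begin with $v_0,\dots,v_i$.

- Choose $S_h$ so that its end $x_h$ is unused, and mark $x_h$ used. There are at least $\kappa d/4-2k\ge\kappa d/8$ choices.
- Choose $\pi_h$ so that all its vertices after $v_i$ are unused, and mark its last vertex $w_h$ used. There are at least $|S_h|/4-2k^2|S_h|/c\ge b/(16c^k)$ choices.

Follow $v_i\dots v_jx_1w_1\dots x_rw_r$ and return to $v_i$ along $\pi_r$. This is a cycle of length $2l+2r=2k$, and different choices give different cycles. So at least $\kappa|F|/(2Q_l)$ directed paths of length $l$ each lie on $\Omega((db)^r)$ cycles of length $2k$. A $2k$-cycle contains $4k$ such paths, and the lemma follows. ∎

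## 5. Proof of Proposition 5

### 5.1 Orders of magnitude

Suppose there is a counterexample for each $M=1,2,\dots$. All quantities now depend on $M$. The following device lets us ignore fixed powers of $K$.

Fix a nonprincipal ultrafilter on $\mathbb N$, and let "most $M$" refer to it. For real sequences, write $x\le x'$ if there is a constant $c$ with $x_M\le x'_M+c\log K_M$ for most $M$. This is a total preorder, and its quotient is a totally ordered real vector space. We work in that space.

For a positive quantity $z$, let $\langle z\rangle$ be the class of $\log z$. For a set, let $\langle\cdot\rangle$ refer to its size. If $\langle z\rangle>0$, then $z$ exceeds any given constant for most $M$. A choice from a fixed finite set is constant for most $M$.

Put $p[a,b]=\langle P[a,b]\rangle$. A window is *cheap* if $p\le2k\langle q\rangle$, and *expensive* otherwise. It is *accessible* if it is reached by a chain of cheap windows as above. A cheap window has $P\le K^Mq^{2k}$ for most $M$. Therefore:

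> **(A)** For every $i$, at least one of $[i,i+k]$ and $[i+k,i+2k]$ is inaccessible.

If $\langle q\rangle=0$, all windows are cheap. So $\langle q\rangle>0$, and we take it as our unit, writing $c$ for $c\langle q\rangle$. Every statement below may be rotated or reflected in $\mathbb Z_{2k}$.

Let $f_i=\langle E_i\rangle-\langle V_i\rangle$ and $g_i=\langle E_i\rangle-\langle V_{i+1}\rangle$. By regularity, these are the classes of both the minimum and the maximum degree along $i\to i+1$ and $i+1\to i$, respectively. Define
$$y_i=k-\langle V_i\rangle,\qquad \sigma_i=k+1-\langle E_i\rangle,\qquad \gamma_i=\frac{f_i+g_i}2-1.$$
Then $f_i,g_i,\sigma_i\ge0$, and
$$\begin{aligned}
\gamma_i&=\tfrac12(y_i+y_{i+1})-\sigma_i,\\
f_i&=1+y_i-\sigma_i=1+\gamma_i+\tfrac12(y_i-y_{i+1}),\\
g_i&=1+y_{i+1}-\sigma_i=1+\gamma_i+\tfrac12(y_{i+1}-y_i).
\end{aligned}\tag{2}$$
Counting all pairs gives
$$p[a,b]\le2k-y_a-y_b. \tag{3}$$
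By (2), $y_i\ge-1$. Also $y_i<1$, since otherwise every window with end $i$ is cheap, contrary to (A).

Counting all paths gives
$$p[a,b]\le W[a,b]:=k+(b-a)+\sum_{i=a}^{b-1}\gamma_i-\tfrac12(y_a+y_b).$$
Extending the window adds $f_b$ or $g_{a-1}$ to $W$. Call a window *overfull* if $W>2k$. Any window that contains an inaccessible window is overfull.

If $\min(f_i,g_i)>1$, then the graph $E_i$ has $N$ vertices with $\langle N\rangle<k$. The supersaturation theorem gives $\langle t\rangle>2k$, contrary to the definition of $q$. Hence $2\gamma_i\le|y_i-y_{i+1}|$. Together with (2), this gives
$$2\gamma_i\le\max(y_i,y_{i+1}). \tag{4}$$

Call link $i$ *positive* if $\gamma_i>0$. Put $\eta=\max_i\gamma_i$ and $\theta=1+\eta$. Suppose $\eta\le0$. As in [DKS], rotate so that $y_0$ is maximal. Then
$$W[0,k]\le W[0,k-1]+1+y_{k-1}\le2k+\tfrac12(y_{k-1}-y_0)\le2k,$$
and likewise $W[-k,0]\le2k$. This contradicts (A). Hence, by (4), $1<\theta<3/2$.

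### 5.2 Probes

A *probe* of length $j\ge1$ at position $i$ is a tree system $F$ (given for most $M$) whose paths use ring edges and follow a fixed walk $i_0,\dots,i_j=i$ of positions. This walk may reverse direction. The *excess* of the probe is
$$\xi=\langle F\rangle+1+y_{i_0}-2k.$$
Members of $F$ have distinct pairs of ends, so
$$\xi\le1-y_i. \tag{5}$$

Windows of length at most 1 are cheap. An expensive window of length $j+1$ with end $i$ gives a probe at $i$ of length $j$ and positive excess: remove the other end position, and direct the canonical paths towards $i$. The excess is positive because degrees out of $V_{i_0}$ have class at most $1+y_{i_0}$. Considering the chain of windows that grows from one end, we get:

> **(B)** An inaccessible window of length $j+1$ gives, at each of its ends, a probe of length at most $j$ and positive excess.

For an arc $i\to i'$, let $u$ be the class of its degrees and $\gamma$ the value of its link. Define its *density* $w$ and its *score* $s$ by
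$$w=u+y_{i'}-1=\gamma+\tfrac12(y_i+y_{i'}),\qquad s=u+w=1+y_i+2\gamma.$$
Opposite arcs have the same density, and always $u>w$. Put $\varphi(u)=\min(u,2u-\theta)$.

**Lemma 7.** Let $F$ be a probe at $i$ of length $j\le k-1$ and excess $\xi>0$. Consider an arc $i\to i'$ with $u>0$.

(a) If $j\le k-2$, there is a probe at $i'$ of length $j+1$ and excess at least $\xi+\varphi(u)$. If in addition $w>0$, then $u<\theta$.

(b) If $w>0$, then $\xi+s\le\max(\theta,2-\xi)$.

*Proof.* Extend $F$ along the arc as in Lemma 6, with $d$ equal to the minimum degree minus $k$. Then $\langle d\rangle=u$. Put $\beta=\langle b\rangle\ge0$. The probe $F^+$ has excess $\xi^+=\xi+u-\beta$, so (5) gives
$$\beta\ge\xi+w. \tag{6}$$
If $\beta>0$, then Lemma 6 gives $l\in[1,j]$ with
$$\langle F\rangle-\langle Q_l\rangle+(k-l)(u+\beta)\le2k. \tag{7}$$
Multiplying maximum degrees along the reversed walk and using (2), we get $\langle Q_l\rangle\le(j-l)\theta+\frac12(y_{i_{j-l}}-y_{i_0})$. So $\beta>0$ implies
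$$(k-l)(u+\beta)\le(j-l)\theta+2-\xi. \tag{8}$$

For (a), the right side of (8) is at most $(k-l)\theta$. Thus $\beta=0$ or $\beta\le\theta-u$, which gives $\xi^+\ge\xi+\varphi(u)$. If $w>0$, then $\varphi(u)<\xi^+\le1-y_{i'}<u$, so $u<\theta$.

For (b), inequality (6) gives $\beta>0$ and $u+\beta\ge\xi+s$. Now use (8) and $j-l\le k-l-1$. ∎

### 5.3 Strong arcs

An arc $i\to i'$ is *strong* if it is of one of two types:

- type I: $\gamma>0$ and $y_i\ge y_{i'}$;
- type II: $w>0$ and $u\ge\theta$.

In both cases $u>1$, $w>0$ and $s>1$. Every positive link carries an arc of type I.

A position is *safe* if no probe at it of length at most $k-2$ has positive excess. By (B), a window of length at most $k-1$ with a safe end is accessible.

Put $r_i=y_i+y_{i+k}$. Position $i$ is *good* if $r_i<0$, and *bad* otherwise. By (3):

> **(C)** If $i$ is bad and $[i,i+k]$ is inaccessible, then $[i,i+k-1]$ and $[i+1,i+k]$ are inaccessible. In particular, $i$, $i+1$, $i+k-1$ and $i+k$ are unsafe.

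**Lemma 8.** The tail $i$ of a strong arc is safe and good. The score $s$ of the arc is less than 2, and every probe at $i$ of length at most $k-1$ has excess at most $1-s/2$.

*Proof.* Suppose $i$ is unsafe. By Lemma 7(a), $u<\theta$, so the arc has type I. We also obtain a probe at $i'$ of length at most $k-1$ and excess $\xi>2u-\theta>0$. The reverse arc has positive density and score $s'>2-u$. Hence
$$\xi+s'>3-\theta>\theta,\qquad 2\xi+s'>5-2\theta>2.$$
This contradicts Lemma 7(b). So $i$ is safe, and by (A) and (C) it is good.

By Lemma 7(b), a probe at $i$ of length at most $k-1$ and excess $\xi>0$ satisfies $\xi\le\max(\theta-s,1-s/2)=1-s/2$. Such a probe exists by (A) and (B). Thus $s<2$, and the bound also holds when $\xi\le0$. ∎

In particular, a link with two unsafe ends is not positive. Let $1+D$ be the largest score of an arc of type I. By (4) and Lemma 8,
$$4\eta\le D<1. \tag{9}$$

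The *companions* of the arc $0\to1$ are the next link, $1$, and the opposite link, $k$. Companions of other arcs are defined by symmetry. Put $\mu=\frac12-\eta>0$.

**Lemma 9.** Let $0\to1$ be a strong arc with score $s=1+a$ and bad head. Then $\gamma_1,\gamma_k\le0$, and:

(i) $y_1<y_0/2-3\gamma_0-\mu$;

(ii) $\gamma_0+\gamma_1+\gamma_k<(3\eta-a)/4$;

(iii) if the arc has type I, then $2\gamma_0+\gamma_1+\gamma_k<0$.

*Proof.* Position $0$ is safe, so $[k+1,2k+1]$ is accessible by (C). By (A) and (C), the windows $[1,k]$ and $[2,k+1]$ are inaccessible. So $1,2,k,k+1$ are unsafe, and $\gamma_1,\gamma_k\le0$.

Take the probe at $1$ given by $[1,k]$, and extend it along $1\to0$. Lemmas 7(a) and 8 give $g_0<\theta$ and
$$Z:=2g_0-\theta-(1-s/2)<0.$$
By (2), $Z=y_1-y_0/2+3\gamma_0+\mu$. This proves (i).

Recall that $a=y_0+2\gamma_0<1$, and that $a\ge4\gamma_0$ for type I by (4). Write $\Sigma=\gamma_0+\gamma_1+\gamma_k$.

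*Case 1: $[2,k]$ is accessible.* Then $[2,k+1]$ is expensive, so $y_2+y_{k+1}<0$. Also $y_k<-y_0$, since $0$ is good. By (2) and (i),
$$4\Sigma\le4\gamma_0+2(y_1+y_2+y_k+y_{k+1})<4\gamma_0+2(y_1-y_0)<-a.$$
This gives (ii) and (iii).

*Case 2: $[2,k]$ is inaccessible.* We claim that
$$2g_1-\theta+Z<0. \tag{10}$$
This is clear if $2g_1\le\theta$. Otherwise $\varphi(g_1)>0$. By (B), there is a probe at $2$ of length at most $k-3$ and positive excess. Extend it along $2\to1$ and then $1\to0$. The result has excess greater than $\varphi(g_1)+2g_0-\theta$. If $g_1\ge\theta$, this is at least $2g_0>1-y_0$, contrary to (5). So $\varphi(g_1)=2g_1-\theta$, and Lemma 8 gives (10).

By (2), $y_2\ge2\gamma_1-y_1$, and therefore
$$2g_1-\theta=1-\eta+2\gamma_1+y_2-y_1\ge1-\eta+4\gamma_1-2y_1.$$
Substitute this in (10) and add $Z<0$. We get $6\gamma_0+4\gamma_1<y_0-2+3\eta$, and so
$$4\Sigma<y_0-2\gamma_0-2+3\eta.$$
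Now $y_0-2\gamma_0=2y_0-a<2-a$ gives (ii). Also $y_0-2\gamma_0=a-4\gamma_0$, which gives (iii) because $a<1$ and $\eta<1/4$. ∎

Call a strong arc *special* if $\gamma\le0$, $w>2D$ and $s>1+3D$.

**Lemma 10.** If a special arc has a bad head, then no arc of type I has a bad head.

*Proof.* By (9), $\mu\ge1/2-D/4$. If $0\to1$ has type I and a bad head, then Lemma 9(i) gives
$$0<y_0+y_1<\tfrac32y_0-\mu\le\tfrac74D-\tfrac12,$$
so $D>2/7$. If $0\to1$ is special and has a bad head, then Lemma 9(i) gives
$$4D<2w=2\gamma_0+y_0+y_1<2y_0-\tfrac a2-\mu<\tfrac32-\tfrac54D,$$
so $D<2/7$. ∎

### 5.4 Two overfull windows

**Lemma 11.** Let $\varepsilon\in\{0,1\}$, and suppose that $I=[0,k]$ and $I'=[k+\varepsilon,2k+\varepsilon]$ are both overfull. Then $\varepsilon=1$, link $0$ is positive, and every special arc lies on link $k$.

*Proof.* We run the argument first for $\varepsilon=0$ and then for $\varepsilon=1$. In the second run we may therefore assume that $[1,k+1]$ and $[k,2k]$ are not overfull.

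Call the links $\varepsilon,\ k+\varepsilon,\ k-1,\ 2k-1$ *outer*. Call the links $i$ and $i+k$ with $\varepsilon<i<k-1$ *inner*. Then
$$0<X:=W(I)+W(I')-4k=2\varepsilon\gamma_0+\tau+\tau'+\sum_{e\text{ inner}}\gamma_e,$$
where $\tau=\gamma_\varepsilon+\gamma_{k+\varepsilon}-r_\varepsilon/2$ and $\tau'=\gamma_{k-1}+\gamma_{2k-1}-r_k/2$.

*The outer links.* If $\varepsilon+1$ is good, put $h=0$. By (2), $\tau\le-\sigma_\varepsilon-\sigma_{k+\varepsilon}$.

If $\varepsilon+1$ is bad, choose $c\in\{\varepsilon+1,k+\varepsilon+1\}$ with $[c,c+k]$ inaccessible, and put $h=g_{c-1}$. By (C), $W[c,c+k-1]>2k$, so $W[c-1,c+k-1]>2k+h$. Being overfull, the latter window is $I$ or $I'$. Hence $X>h$. By (2),
$$\tau-\frac h2=\gamma_{c+k-1}-\frac{\sigma_{c-1}}2-\frac{1+y_{c+k-1}}2\le\gamma_{c+k-1}-\frac{\sigma_{c-1}}2.$$
In this case call the outer link $c+k-1$ *spare*. By (C), both its ends are unsafe, and so is position $c+1$.

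The reflection $i\mapsto\varepsilon-i$ exchanges $I$ with $I'$ and $\tau$ with $\tau'$. So we treat $\tau'$ in the same way, obtaining $h'$ and possibly a second spare link. In all cases $X>(h+h')/2$.

Let $S$ consist of the spare links and the inner links that have a bad end. Let $R$ consist of all other inner and outer links. If link $i$ has two good ends, then $\gamma_i+\gamma_{i+k}\le-\sigma_i-\sigma_{i+k}$. Altogether,
$$0<2\varepsilon\gamma_0+\sum_{e\in S}\gamma_e-\frac12\sum_{e\in R}\sigma_e. \tag{11}$$

*The links in $S$.* Consider a strong arc on a link of $S$. Its tail is safe and good, so its link is inner and its head is bad.

We check that both companions lie in $S$. The opposite link is inner and has a bad end. The next link has a bad end, so it lies in $S$ if it is inner. If it is outer, then by reflection we may assume that the arc is $c+1\to c$ or $c+k+1\to c+k$. The first is impossible, since $c+1$ is unsafe. For the second, the next link is spare.

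Let each arc of type I on a link of $S$ charge its two companions, which are not positive. No link is charged more than twice. Indeed, a link is charged as a next link at most once through each of its bad ends. It is charged as an opposite link at most once, and in that case it has only one bad end. By Lemma 9(iii), each positive $\gamma_e$ is cancelled by half the sum of the values of its companions. Hence $\sum_{e\in S}\gamma_e\le0$, and (11) gives $\varepsilon=1$ and $\gamma_0>0$.

*Special arcs.* Suppose a special arc lies on a link $e\ne k$. Since $\gamma_e\le0$, also $e\ne0$, so $e\in R\cup S$.

If $e\in R$, then $\sigma_e=w-2\gamma_e>2D\ge8\eta$.

If $e\in S$, the arc has a bad head. By Lemma 10, $S$ then contains no positive link. So Lemma 9(ii) gives $\sum_{e'\in S}\gamma_{e'}<(3\eta-3D)/4\le-9\eta/4$.

Both cases contradict (11), because $\gamma_0\le\eta$. ∎

### 5.5 The contradiction

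Rotate so that $0$ is the tail of an arc of type I with the largest score $\delta=1+D$. By (A) and reflection, we may assume that $[0,k]$ is inaccessible. Since $0$ is safe, $[0,k-1]$ is accessible, and so $[0,k]$ is expensive. For $1\le l\le k$, put
$$A_l=p[0,k-1]+f_{k-1}-\sum_{i=l}^{k-1}(f_i-\delta).$$
Then $A_k\ge p[0,k]>2k$.

The canonical paths of $[0,k-1]$, directed towards $0$, form a probe of positive excess with $\langle Q_l\rangle\le f_l+\dots+f_{k-2}$. Extend it along the chosen arc. By (6), $\beta>0$ and $u+\beta>\delta$. So (7) gives $A_l\le2k$ for some $l\in[1,k-1]$.

Take the largest such $l$. Then $f_l>\delta$, and if $l\le k-2$, also $f_l+f_{l+1}>2\delta$. Link $l$ is not positive, since otherwise its arc of type I would have score greater than $1+y_l\ge f_l>\delta$.

*Case 1: $l=k-1$.* Since $g_{-1}\le1+y_0\le\delta$,
$$p[-1,k-1]\le p[0,k-1]+\delta=A_{k-1}\le2k.$$
So $[-1,k-1]$ is accessible, and $[k-1,2k-1]$ is overfull by (A). The window $[2k,3k]=[0,k]$ is also overfull. Lemma 11, rotated by $k-1$, says that link $k-1$ is positive. This is a contradiction.

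*Case 2: $l\le k-2$.* The arc $l\to l+1$ has $u=f_l>\delta\ge\theta$ and $w\ge f_l+f_{l+1}-2>2D$. It is therefore special.

By Lemma 11, $[k,2k]$ is not overfull. So there is $i\in[0,k-1]$ such that $[i,i+k]$ is overfull and $[i+1,i+k+1]$ is not. By (A), $[i+k+1,i+2k+1]$ is overfull. Lemma 11, rotated by $i$, forces $l\equiv i+k\pmod{2k}$. This is impossible, since $1\le l\le k-2$.

This proves Proposition 5, and with it Theorem 1. ∎

## 6. Proof of Theorem 2

For every prime power $z$ there is a generalized quadrangle of order $(z,z^2)$ [PT]. It has $(z+1)(z^3+1)$ points and $(z^2+1)(z^3+1)$ lines. Each line has $z+1$ points, and the incidence graph has girth 8.

Let $A$ be the set of points. Let $B$ consist of $b=10^8$ copies of each line, and join each copy to the points of its line. As $z\to\infty$,
$$|A|\sim z^4,\qquad|B|\sim bz^5,\qquad m\sim bz^6.$$
Since $b^{1/3}>300$, we have $m\ge300\big(|A|+|B|+(|A||B|)^{2/3}\big)$ for large $z$. The conjecture therefore predicts $\Omega(z^9)$ cycles of length 6.

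The three points of a 6-cycle are pairwise collinear. By the girth condition they lie on one line, and the other three vertices are copies of that line. Hence $t=O(z^5\cdot z^3)=O(z^8)$. ∎
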